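\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corA}[theoremA]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\id}{id}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Z}{\mathbb{Z}}
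\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pow}[1]{[\![#1]\!]}

\begin{document}
\begin{center}\LARGE{Witt vectors and the Artin representation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct the Artin and Swan representations of a Galois extension $L/K$ of local fields directly from the Witt vectors of $\OO_L$. The problem of finding a direct construction goes back to Weil. It was solved in equal characteristic by Katz and by Laumon, and our construction also applies in mixed characteristic. There the Swan representation is the cokernel of an explicit square matrix of power series in the Verschiebung. The main input is a calculation of the invariants of $W(\OO_L)$ modulo transfers, whose result can be expressed through the ghost map of the Witt vectors with coefficients in a twisted bimodule. As applications, we determine the Galois module $W(\OO_L)$ up to relatively projective summands, and we express the Swan conductor as the number of zeros of a $p$-adic power series.
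\end{abstract}

\tableofcontents

\section*{Introduction}
\phantomsection\addcontentsline{toc}{section}{Introduction}

In \cite{Artin} Artin attaches to a finite Galois extension $L/K$ of local fields a class function on its Galois group, and proves that it is the character of a representation. The argument, in its modern form a combination of Brauer induction and the Hasse--Arf theorem \cite[VI \S2]{Serre}, shows that certain multiplicities are non-negative integers. It does not exhibit a vector space on which the group acts. Weil \cite{Weil} asked for a direct construction of this representation, and the question was taken up by Serre \cite{SerreRat}. If $p$ is the residue characteristic, the representation can be realised over $\Q_\ell$ for $\ell\neq p$, but in general neither over $\Q$ nor over $\Q_p$ \cite{SerreRat}. Fontaine \cite{Fontaine} showed that it can be realised over the fraction field of the Witt vectors of the residue field. These are again existence theorems.

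When $K$ has characteristic $p$, Weil's question was answered by Katz \cite[\S1.6]{Katz}, using the cohomology of a cover of the projective line, and by Laumon \cite[\S2.6]{Laumon}, using the local Fourier transform (see \cite{Abe} for the relation between the two). Both constructions regard $K$ as a local field of a curve over the residue field. A $p$-adic field is not of this form, and as far as we know the question has remained open in mixed characteristic. In this paper we answer it by a construction which is local and works in every characteristic.

Let $L/K$ be a totally ramified Galois extension of complete discretely valued fields, with Galois group $G$ and perfect residue field $k$ of characteristic $p$ (the general case reduces to this one, see Remark \ref{general}). For a uniformiser $\pi$ of $L$ and $g\neq 1$ in $G$ we set $i(g)=v_L(g\pi-\pi)$. The Artin and Swan characters are defined by
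\[
a(g)=-i(g)\qquad\mbox{and}\qquad \sw(g)=1-i(g)\qquad\mbox{for } g\neq 1,
\]
and by the condition that the sum of their values over $G$ is zero. Their difference is the character of the regular representation modulo its invariants, so the problem is to realise $\sw$.

Write $G=P\rtimes C$, where $P$ is the wild inertia group and $C$ has order prime to $p$. The $p$-typical Witt vectors $W(\OO_L)$ form a representation of $G$ over $\Lambda=W(k)$, of infinite rank. Let $\rho\colon W(\OO_L)\to W(\OO_L)^P$ be a $\Lambda[C]$-linear retraction onto the invariants. Such retractions always exist, and in mixed characteristic every uniformiser of $L$ determines one by an explicit formula (Proposition \ref{retraction}). We define the \emph{normal basis map}
\[
\iota\colon W(\OO_L)\longrightarrow E:=\{f\colon G\to W(\OO_L)^P\ |\ f(cg)=cf(g)\mbox{ for } c\in C\}
\]
by $\iota(x)(g)=\rho(gx)$, and we set
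\[
S_{L/K}:=\coker(\iota).
\]
When $G$ is a $p$-group the target is simply $W(\OO_K)[G]$. For a suitable linear form $L\to K$ the same formula gives the isomorphism $L\cong K[G]$ of the normal basis theorem. Our main result, proved in \S\ref{secconstr} and \S\ref{secchar}, says that its failure to be an isomorphism on Witt vectors is exactly the Swan representation.

\begin{theoremA}\label{A}
The map $\iota$ is injective, its cokernel $S_{L/K}$ is free of finite rank over $\Lambda$, and the character of $G$ on $S_{L/K}$ is the Swan character. Consequently $S_{L/K}\oplus \Lambda[G]/\Lambda$ is a lattice in the Artin representation.
\end{theoremA}

The proof uses only elementary ramification theory. In particular the theorems of Artin, Hasse--Arf and Fontaine are not used, and they follow from Theorem \ref{A}.

The coinvariants of $S_{L/K}$ under $P$ are the cokernel of the transfer $W(\OO_L)\to W(\OO_L)^P$, and the heart of the proof is the calculation of this cokernel. The answer can be expressed in terms of the Witt vectors with coefficients of Dotto, Krause, Nikolaus and Patchkoria \cite{DKNP1,DKNP2}. In \cite{DKNP2} they replace the powers in the Witt polynomials by cyclic tensor powers of a bimodule, and the multiples of $p$ by transfers. They then use the top ghost map to describe invariants modulo transfers, in the case of free modules over suitable commutative rings. For the bimodule obtained by twisting a ring by a Galois automorphism, the tensor powers become Galois norms $N$. Similarly, the identity $p=VF$ of characteristic $p$ becomes a congruence $\tr[b]\equiv V[Nb]$ for Teichm\"uller vectors. In \S\ref{sectransfer} this congruence leads to the following description.

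\begin{theoremA}\label{B}
Suppose that $G$ has order $p$, and let $t=i(\sigma)-1$ for a generator $\sigma$. Then $b\mapsto [Nb]$ induces a ring isomorphism
\[
\OO_L/\m_L^t\stackrel{\cong}{\longrightarrow} W(\OO_K)/\tr W(\OO_L).
\]
\end{theoremA}

The study of the Galois cohomology of $W(\OO_L)$ was begun by Hesselholt \cite{HessGal}. He conjectured that $H^1(G;W(\OO_L))$ vanishes, and this was proved by Hogadi and Pisolkar \cite{HP1,HP2} (see also \cite{Ong}). Their theorem is the second ingredient of Theorem \ref{A}.

The lattice $S_{L/K}$ is defined using $\rho$, much as Katz's representation is defined using a uniformiser, and some choice is unavoidable (Remark \ref{nofunctor}). Its isomorphism class is nevertheless intrinsic, even integrally, as we show in \S\ref{secunique}.

\begin{theoremA}\label{C}
Up to isomorphism, $S_{L/K}$ is the only $\Lambda[G]$-lattice without non-zero $P$-invariants which is the cokernel of an embedding of $W(\OO_L)$ into a relatively projective $\Lambda[G]$-module. For every normal subgroup $H$ of $G$ there is an isomorphism $S_{L/K}^H\cong S_{L^H/K}$, and for every subgroup $H$ and integer $n$ there is an isomorphism
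\[
\hat{H}^n(H;W(\OO_L))\cong \hat{H}^{n-1}(H;S_{L/K}).
\]
\end{theoremA}

Here relatively projective means a summand of a module induced from the trivial group. This characterisation determines $W(\OO_L)$ up to relatively projective summands. In \S\ref{secKatz} we use it to show that for $p$-groups in equal characteristic, $S_{L/K}$ is given by the Witt vector cohomology of the curve used by Katz.

In mixed characteristic $\rho$ can be chosen to commute with the Verschiebung $V$, and then $\iota$ is a square matrix of power series in $V$. This gives a formula for the Swan conductor, which is made precise in \S\ref{seczeros}.

\begin{corA}\label{D}
Suppose that $K$ is a finite extension of $\Q_p$ with residue field $\F_{p^f}$, and let $U$ be a lattice in a $p$-adic representation of $G$. The determinant of $\Hom_G(U,\iota)$ is a power series in $V^f$, and its number of zeros in the open unit disc is the Swan conductor of $U$.
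\end{corA}

Our construction is $p$-adic. It does not produce the $\ell$-adic forms of the Swan representation whose existence is proved in \cite{SerreRat}.

\section{The Galois cohomology of the Witt vectors}

Throughout the paper $L/K$, $G$, $k$ and $\Lambda$ are as in the introduction. For subgroups $H\leq H'$ we write $\tr_H^{H'}$ for the transfer from $H$-invariants to $H'$-invariants, and $N_H(x)=\prod_{h\in H}hx$ for the norm. We abbreviate $\tr=\tr_1^G$ and $N=N_G$. We will need the following facts of ramification theory.

\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} The map $\theta\colon G\to k^\times$ which sends $g$ to the class of $g\pi/\pi$ is a homomorphism. Its kernel $P$ is a $p$-group and has a complement $C$. In particular $i(g)=1$ if and only if $g\notin P$. The number $i(g)$ depends only on the subgroup generated by $g$ \cite[IV \S\S1--2]{Serre}.
\item\label{R2} If $H$ is normal in $G$ and $g\notin H$, the function $i$ of the extension $L^H/K$ satisfies $i(gH)=|H|^{-1}\sum_{h\in H}i(gh)$ \cite[IV, Proposition 3]{Serre}.
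\item\label{R3} If $c\in G$ commutes with $1\neq z\in P$, then $\theta(c)^{i(z)-1}=1$ \cite[IV, Proposition 9]{Serre}.
\item\label{R4} If $G=\langle\sigma\rangle$ has order $p$ and $t=i(\sigma)-1$ is its ramification break, then $\tr(\m_L^j)=\m_K^{r}$ with $r=\lfloor (j+(t+1)(p-1))/p\rfloor$ \cite[V \S3]{Serre}. Since $r=t-\lfloor (t-j)/p\rfloor$, this gives
\[
\tr(\m_L^j)\subset\m_K^{j+1}\ \mbox{ for } 0\leq j<t,\qquad\mbox{and}\qquad \tr(\m_L^t)=\m_K^t.
\]
\end{enumerate}

The general facts on $\Lambda[G]$-modules that we use are collected in Appendix \ref{app}.

\subsection{Witt vectors and power series}\label{secseries}

For a commutative ring $R$ we denote by $W(R)$ the ring of $p$-typical Witt vectors. It is complete for the filtration by the ideals $V^nW(R)$, and the vector $(a_0,a_1,\dots)$ is equal to $\sum_nV^n[a_n]$. For an ideal $J$ of $R$ we let $W(J)$ be the kernel of $W(R)\to W(R/J)$. It consists of the vectors with all coordinates in $J$, so it is closed and stable under $V$. The group $G$ acts on $W(\OO_L)$ coordinatewise, and hence $W(\OO_L)^H=W(\OO_{L^H})$ for every subgroup $H$.

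The ring $W(\OO_K)$ is canonically a $\Lambda$-algebra. In characteristic $p$ the structure map is induced by $k\subset\OO_K$. In characteristic zero it is the composite $\Lambda\to W(\Lambda)\to W(\OO_K)$, where the first map has ghost components $(\lambda,\varphi\lambda,\varphi^2\lambda,\dots)$ and $\varphi$ is the Frobenius of $\Lambda$. In both cases $G$ acts $\Lambda$-linearly on $W(\OO_L)$, and $\lambda V(x)=V(\varphi(\lambda)x)$.

We call a $\Lambda$-module \emph{complete} if it is $p$-torsion free and $p$-adically complete and separated, and a \emph{lattice} if it is free of finite rank. The module $W(\OO_L)$ is complete. Indeed, it is $p$-torsion free because the ghost map is injective in characteristic zero, and because $p=VF$ with $F$ injective in characteristic $p$. It is moreover the limit of the modules $W_n(\OO_L)$. These are lattices in the first case and are killed by $p^n$ in the second, and a limit of $p$-adically complete modules is $p$-adically complete.

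Every element of the group $\mathbb{W}(R)=1+TR\pow{T}$ is uniquely a product $\prod_{m\geq 1}(1-a_mT^m)$, and
\[
q\colon \mathbb{W}(R)\longrightarrow W(R),\qquad \prod_{m\geq 1}(1-a_mT^m)\longmapsto (a_1,a_p,a_{p^2},\dots)
\]
is a natural group homomorphism. On $\Z_{(p)}$-algebras it has a natural additive section (see e.g. \cite[\S1]{HessBig}). This description gives a short proof of the theorem of Hogadi and Pisolkar, which we include for completeness.

\begin{theorem}[\cite{HP1,HP2}]\label{H1}
For every subgroup $H$ of $G$ we have $H^1(H;W(\OO_L))=0$.
\end{theorem}

\begin{proof}
Since $W(\OO_L)$ is an equivariant summand of $\mathbb{W}(\OO_L)$, it suffices to show that every cocycle $(u_h)_{h\in H}$ with values in $\mathbb{W}(\OO_L)$ is a coboundary. By Hilbert's Theorem 90 there is a non-zero element $x$ of the fraction field of $\OO_L\pow{T}$ with $h(x)=u_hx$ for all $h$. After multiplying by the norm of a denominator we may assume that $x\in\OO_L\pow{T}$.

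By the Weierstrass preparation theorem, every non-zero element of $\OO_L\pow{T}$ is uniquely a product $bvf$, where $b\in\OO_L\setminus\{0\}$, $v\in\mathbb{W}(\OO_L)$ and $f$ is a distinguished polynomial. Write $x=bvf$. Then
\[
h(b)\cdot h(v)\cdot h(f)=h(x)=b\cdot (u_hv)\cdot f
\]
are two such factorisations, and therefore $u_h=h(v)/v$.
\end{proof}

\subsection{Twisted coefficients and the cokernel of the transfer}\label{sectransfer}

We first spell out the ghost maps of \cite[\S1.1]{DKNP2} for a twisted bimodule. Let $R$ be a commutative ring with an action of a cyclic group $\Gamma=\langle\sigma\rangle$ of order $p^r$, and let $R_\sigma$ be $R$ with the bimodule structure $a\cdot x\cdot b=ax\sigma(b)$. The map
\[
x_0\otimes\dots\otimes x_{n-1}\longmapsto x_0\,\sigma(x_1)\cdots\sigma^{n-1}(x_{n-1})
\]
identifies the $n$-th tensor power of $R_\sigma$ over $R$ with $R_{\sigma^n}$. For $n=p^r$ it identifies the cyclic tensor power with $R$, and the cyclic permutation with $\sigma$. Writing $\Gamma_j$ for the subgroup of order $p^j$, the top ghost map of the Witt vectors with coefficients in $R_\sigma$ is therefore
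\begin{equation}\label{ghost}
w_r(x_0,\dots,x_r)=\sum_{j=0}^r\tr_{\Gamma_j}^{\Gamma}N_{\Gamma_j}(x_{r-j})\ \in R^\Gamma.
\end{equation}
Following \cite[\S1.3]{DKNP2} we consider it modulo the image of $\tr_1^\Gamma$. For $r=1$ we obtain the map
\begin{equation}\label{w1}
w_1\colon R\longrightarrow R^\Gamma/\tr_1^\Gamma R,\qquad x\longmapsto N_\Gamma(x),
\end{equation}
which is a ring homomorphism. Indeed, the terms in the expansion of $N_\Gamma(x+y)$ are indexed by the subsets of $\Gamma$, and $\Gamma$ acts freely on the proper non-empty ones.

\begin{rem}
The map \eqref{w1} need not be surjective, as the trivial action on $\F_p[x]$ shows. The isomorphism of \cite[\S1.3]{DKNP2} concerns untwisted free modules and does not apply to $R=W(\OO_L)$, so we analyse this case directly.
\end{rem}

Until Corollary \ref{generators} we assume that $G$ has order $p$, with ramification break $t$. The next lemma is the twisted form of the identity $p[b]=V[b^p]$ for $\F_p$-algebras.

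\begin{lemma}\label{congruence}
Let $I$ be an ideal of $\OO_L$, and let $J=\tr(I)\subset\OO_K$. For every $(b_0,b_1,\dots)\in W(I)$ we have
\[
\tr(b_0,b_1,\dots)\equiv(0,Nb_0,Nb_1,\dots)\mod W(J).
\]
\end{lemma}

\begin{proof}
The transfer commutes with $V$ and is continuous, so it suffices to prove that $\tr[b]\equiv V[Nb]$ for $b\in I$. By naturality of $q$, the vector $\tr[b]$ is the image under $q$ of the polynomial $\prod_{g\in G}(1-g(b)T)\in\OO_K[T]$. For $0<m<p$ its coefficient of $T^m$ is, up to sign, the sum of the products $\prod_{g\in A}g(b)$ over the subsets $A\subset G$ with $m$ elements. These products lie in $I$ and $G$ permutes the subsets freely, so the coefficient lies in $J$. The top coefficient $(-1)^pNb$ is congruent to $-Nb$ modulo $J$, because $pNb=\tr(Nb)\in J$. Thus the polynomial is congruent to $1-N(b)T^p$ modulo $J$, and $q(1-N(b)T^p)=V[Nb]$.
\end{proof}

Let $Q=W(\OO_K)/\tr W(\OO_L)$, and let $Q^j$ be the image of $W(\m_K^j)$ in $Q$. The following is a more precise form of Theorem \ref{B}. The filtration argument is modelled on the classical study of the norm on unit groups in \cite[V \S3]{Serre}.

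\begin{theorem}\label{cokertr}
We have $Q^t=0$, and for $0\leq j<t$ the initial Witt coordinate induces a $\Lambda$-linear isomorphism
\[
Q^j/Q^{j+1}\cong\m_K^j/\m_K^{j+1}.
\]
Moreover the ghost map \eqref{w1} of $W(\OO_L)$ induces a ring isomorphism $\OO_L/\m_L^t\cong Q$, which sends $b$ to $[Nb]$.
\end{theorem}

\begin{proof}
Since $N(\m_L^j)\subset\m_K^j$, Lemma \ref{congruence} and \ref{R4} show that $\tr W(\m_L^j)\subset W(\m_K^j)$ for $0\leq j\leq t$.

We claim that this is an equality for $j=t$. Let $y\in W(\m_K^t)$. By \ref{R4} its initial coordinate is $\tr(b_0)$ for some $b_0\in\m_L^t$. Then $y-\tr[b_0]$ lies in $W(\m_K^t)$ and has initial coordinate zero, so it is equal to $Vy'$ with $y'\in W(\m_K^t)$. Repeating this with $y'$, we find $b_0,b_1,\dots\in\m_L^t$ with $y=\tr(\sum_nV^n[b_n])$. Hence $Q^t=0$, and $Q$ is the cokernel of the map of finitely filtered modules
\[
\tr\colon W(\OO_L)/W(\m_L^t)\longrightarrow W(\OO_K)/W(\m_K^t).
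\]

Let $0\leq j<t$. The Witt coordinates identify $W(\m_L^j)/W(\m_L^{j+1})$, as a set, with the sequences in $\m_L^j/\m_L^{j+1}$, and similarly for $K$. By Lemma \ref{congruence} and \ref{R4}, the transfer acts on the $j$-th graded piece by
\[
(b_0,b_1,\dots)\longmapsto(0,Nb_0,Nb_1,\dots).
\]
In the bases $\pi^j$ and $(N\pi)^j$, the map $N\colon\m_L^j/\m_L^{j+1}\to\m_K^j/\m_K^{j+1}$ is the $p$-th power map of $k$, which is bijective. The transfer is therefore injective on the $j$-th graded piece, and its image is the kernel of the initial coordinate. By the snake lemma, the graded pieces of $Q$ are the cokernels of these injective maps. This proves the first statement.

For $x\in W(\OO_L)$ the identity $V(a)V(b)=pV(ab)$ gives $N(Vx)=p^{p-1}V(Nx)$. This lies in $pW(\OO_K)$, and hence in the image of the transfer. The ring homomorphism \eqref{w1} thus factors through $W(\OO_L)/VW(\OO_L)=\OO_L$, and there it sends $b$ to $N[b]=[Nb]$. It maps $\m_L^j$ into $Q^j$, and for $j<t$ it induces the bijection $N$ above on graded pieces. It is therefore surjective with kernel $\m_L^t$.
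\end{proof}

We now let $G$ be arbitrary again. Choose normal subgroups $1=P_0<P_1<\dots<P_r=P$ of $P$ with $|P_j|=p^j$, and let $t_j$ be the ramification break of $L^{P_{j-1}}/L^{P_j}$.

\begin{cor}\label{generators}
The $\Lambda$-module $W(\OO_L)^P/\tr_1^PW(\OO_L)$ has finite length, and it is generated by the elements
\[
\tr_{P_j}^PN_{P_j}[\pi^m],\qquad 1\leq j\leq r,\quad 0\leq m<t_j.
\]
\end{cor}

\begin{proof}
The submodules $M_j=\tr_{P_j}^P(W(\OO_L)^{P_j})$ increase from $M_0=\tr_1^PW(\OO_L)$ to $M_r=W(\OO_L)^P$. The map $\tr_{P_j}^P$ induces a surjection onto $M_j/M_{j-1}$ from the module $Q$ of the extension $L^{P_{j-1}}/L^{P_j}$. By Theorem \ref{cokertr} this module has length $t_j$. It is generated by the $[N_{P_j}\pi^m]$ with $m<t_j$, because $N_{P_j}\pi$ is a uniformiser of $L^{P_j}$.
\end{proof}

When $P$ is cyclic these generators are the terms of the ghost map \eqref{ghost}, evaluated on Teichm\"uller vectors.

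\section{The Swan representation}

In this section we abbreviate $M=W(\OO_L)$, and we fix a complement $C$ of $P$ in $G$. The character of a $\Lambda[G]$-lattice $X$ is denoted by $\chi_X$.

\subsection{The normal basis map}\label{secconstr}

By a \emph{retraction} we mean a $\Lambda[C]$-linear map $\rho\colon M\to M^P$ which is the identity on $M^P$. Since $|C|$ is invertible in $\Lambda$, every $\Lambda$-linear map $\rho'\colon M\to M^P$ which is the identity on $M^P$ gives a retraction $|C|^{-1}\sum_{c\in C}c\rho'c^{-1}$, which we call its average.

Let $\Lambda\pow{V}$ be the ring of series $\sum_{m\geq 0}V^m\lambda_m$, with the commutation rule $\lambda V=V\varphi(\lambda)$. It acts on $M$, and this action commutes with that of $G$. The basis in the next proposition is a $V$-basis in the sense of Cartier theory.

\begin{prop}\label{retraction}
Retractions exist. Suppose moreover that $K$ has characteristic zero. Let $\pi$ be a uniformiser of $L$, let $\varpi=N_P(\pi)$, and let $e$ be the absolute ramification index of $L^P$. Then $M$ is a free $\Lambda\pow{V}$-module with basis
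\[
[\varpi^a\pi^j],\qquad 0\leq a<e,\quad 0\leq j<|P|,
\]
and the elements with $j=0$ form a basis of $M^P$. In particular, the average of the projection which kills the basis elements with $j\neq0$ is a $\Lambda\pow{V}$-linear retraction $\rho_\pi$.
\end{prop}

\begin{proof}
The modules $M$ and $M^P=W(\OO_{L^P})$ are complete. The inclusion $M^P\to M$ is injective modulo $p$ because $M$ is $p$-torsion free. By Lemma \ref{complete} it has a $\Lambda$-linear left inverse, whose average is a retraction.

In characteristic zero the elements $\varpi^a\pi^j$ form a $\Lambda$-basis of $\OO_L=M/VM$. Since $V$ is injective, every $x\in M$ is uniquely of the form $\sum_{a,j}\lambda_{a,j}[\varpi^a\pi^j]+Vx'$. Iterating this and using $V$-adic completeness gives a unique expansion
\[
x=\sum_{m\geq 0}\sum_{a,j}V^m\big(\lambda_{m,a,j}[\varpi^a\pi^j]\big).
\]
The same argument applies to $\OO_{L^P}$ with its basis $\varpi^a$.
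\end{proof}

\begin{defn}\label{defS}
Let $E$ be the module of functions $f\colon G\to M^P$ such that $f(cg)=cf(g)$ for all $c\in C$, with the action $(hf)(g)=f(gh)$. The \emph{normal basis map} of a retraction $\rho$ is the $\Lambda[G]$-linear map
\[
\iota\colon M\longrightarrow E,\qquad \iota(x)(g)=\rho(gx).
\]
We call its cokernel $S=S_{L/K}$ the \emph{Swan lattice}.
\end{defn}

Restriction to $P$ identifies $E$, as a $\Lambda[P]$-module, with the module of all functions $P\to M^P$. In particular $E$ is complete. It is also relatively projective over $G$, since averaging over $C$ splits it off the module of all functions $G\to M^P$.

\begin{prop}\label{lattice}
The map $\iota$ is injective and $S$ is a lattice. Moreover
\[
S^P=0\qquad\mbox{and}\qquad S_P\cong M^P/\tr_1^PM,
\]
and $\iota$ induces an isomorphism $(M/p)^P\cong(E/p)^P$.
\end{prop}

\begin{proof}
Evaluation at $1$ is an isomorphism $E^P\to M^P$, and $\iota(x)(1)=x$ for $x\in M^P$. Thus $\iota$ restricts to an isomorphism $M^P\to E^P$. We have $(M/p)^P=M^P/p$ by Theorem \ref{H1}, and $(E/p)^P=E^P/p$ by Lemma \ref{relproj}. This proves the last statement. By Lemma \ref{pgroup} it follows that $\iota$ is injective and that $S$ is complete. The exact sequence
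\[
M^P\stackrel{\cong}{\longrightarrow}E^P\longrightarrow S^P\longrightarrow H^1(P;M)=0
\]
shows that $S^P=0$.

The map $f\mapsto\sum_{h\in P}f(h)$ is an isomorphism $E_P\to M^P$, and it sends $\iota(x)$ to $\rho(\tr_1^Px)=\tr_1^Px$. Hence $S_P\cong M^P/\tr_1^PM$. This has finite length by Corollary \ref{generators}, and therefore $S$ is a lattice by Lemma \ref{pgroup}.
\end{proof}

The proof shows that $S$ is generated over $\Lambda[P]$ by the functions supported on $C$ whose value at $1$ is one of the elements of Corollary \ref{generators}.

\begin{example}\label{examples}\
\begin{enumerate}
\item If $L/K$ is tame then $\iota$ is an isomorphism and $S=0$.
\item Let $L$ be a ramified quadratic extension of $\Q_2$ with Galois group $\{1,\sigma\}$, and let $\rho=\rho_\pi$. Then $M$ has the basis $1,[\pi]$ over $\Z_2\pow{V}$, and $E\cong\Z_2\pow{V}^2$. Since $[\sigma\pi]=\tr[\pi]-[\pi]$, we find $\iota(1)=(1,1)$ and $\iota[\pi]=(0,\tr[\pi])$. Therefore
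\[
S\cong\Z_2\pow{V}/(d),\qquad\mbox{where }\ \tr[\pi]=d\cdot 1,\quad d=\sum_m d_mV^m.
\]
The coefficients are determined by the ghost components, that is by the equations $\sum_{m\leq n}2^md_m=\tr(\pi^{2^n})$. For $\pi=1+\sqrt{-1}$ and for $\pi=\sqrt{2}$ they give respectively
\[
d=2-V-2V^2+5V^3+\dots\qquad\mbox{and}\qquad d=2V+V^2+3V^3+\dots.
\]
Thus $S$ has rank $1$ for $\Q_2(\sqrt{-1})$ and rank $2$ for $\Q_2(\sqrt{2})$. These are the Swan conductors of the two quadratic characters.
\end{enumerate}
\end{example}

\subsection{The character of the Swan lattice}\label{secchar}

We compute the character by an induction which passes to subgroups and quotients of $G$. For this we single out the properties of Definition \ref{defS} that these operations preserve.

\begin{defn}
A \emph{coresolution} for $L/K$ is an exact sequence of $\Lambda[G]$-modules
\[
0\longrightarrow W(\OO_L)\longrightarrow E'\longrightarrow S'\longrightarrow 0
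\]
in which $E'$ is relatively projective and $S'$ is a lattice.
\end{defn}

By Proposition \ref{lattice} the normal basis map defines a coresolution. The restriction of a coresolution to a subgroup $H$ is a coresolution for $L/L^H$. If $H$ is normal, then Theorem \ref{H1} and Lemma \ref{relproj} show that its $H$-invariants form a coresolution for $L^H/K$.

\begin{prop}\label{singular}
For every coresolution and every $g\in G$ of order divisible by $p$ we have $\chi_{S'}(g)=1-i(g)$.
\end{prop}

\begin{proof}
By restriction we may assume that $g$ generates $G$. Write $g=sc$, where $s$ has order $p^r$ with $r\geq 1$ and $c$ has order $m$ prime to $p$. Let $Z$ be the subgroup of order $p$. By \ref{R1} the element $\theta(c)\in k^\times$ has order $m$, so $\Lambda$ contains the group $\mu_m$ of all $m$-th roots of unity. Every $\Lambda[G]$-module $X$ is therefore the direct sum of the eigenspaces $X_\eta$ of $c$, for $\eta\in\mu_m$. We argue by induction on $r$, for all extensions at once.

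Suppose that $r=1$, so that $s$ generates $Z$, and let $t=i(s)-1$. The Tate cohomology of $E'$ vanishes, so there are $c$-equivariant isomorphisms
\[
\hat{H}^0(Z;S')\cong H^1(Z;M)=0\qquad\mbox{and}\qquad\hat{H}^{-1}(Z;S')\cong M^Z/\tr_1^ZM=:Q.
\]
By Theorem \ref{cokertr} for $L/L^Z$, the module $Q$ has a $c$-stable filtration with graded pieces $\m_{L^Z}^j/\m_{L^Z}^{j+1}$ for $0\leq j<t$. The $j$-th piece is spanned by $(N_Z\pi)^j$, so $c$ acts on it by $\theta(c)^{pj}$. Now $\theta(c)^p$ has order $m$, and $m$ divides $t$ by \ref{R3}. It follows that every eigenspace $Q_\eta$ has length $t/m$. By Lemma \ref{herbrand} the trace of $s$ on $S'_\eta$ is $-t/m$, and hence
\[
\chi_{S'}(g)=-\frac{t}{m}\sum_{\eta\in\mu_m}\eta=\begin{cases}-t&\mbox{if } m=1,\\ 0&\mbox{if } m>1.\end{cases}
\]
This is $1-i(g)$ in both cases, since $i(g)=1$ for $m>1$ by \ref{R1}.

Suppose now that $r\geq 2$, and let $X=(S'/S'^Z)[1/p]$. On $X$ the element $s$ is annihilated by the cyclotomic polynomial $\Phi_{p^r}$. This polynomial is irreducible over $\Lambda[1/p]$ by Eisenstein's criterion, and the sum of its roots is zero because $r\geq2$. Thus $s$ has trace zero on every $X_\eta$, and so $g$ has trace zero on $X$. By the inductive hypothesis for $L^Z/K$,
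\[
\chi_{S'}(g)=\chi_{S'^Z}(gZ)=1-i(gZ).
\]
Since $r\geq 2$, every element of the coset $gZ$ generates $G$. Therefore $i(gZ)=i(g)$ by \ref{R1} and \ref{R2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{lattice} it remains to show that the class function $\delta=\chi_S-\sw$ is zero. By Proposition \ref{singular} it vanishes on the elements of order divisible by $p$.

Since $S^P=0$, the operator $\sum_{h\in P}h$ is zero on $S$, and so the sum of $\chi_S$ over each coset of $P$ is zero. The same holds for $\sw$, which is supported on $P$ and has total sum zero. Thus $\delta$ sums to zero over each coset of $P$.

Let $g$ have order prime to $p$. Any element $g'\in gP$ of order prime to $p$ generates a complement of $P$ in $P\langle g\rangle$. By the Schur--Zassenhaus theorem some element of $P$ conjugates $\langle g'\rangle$ to $\langle g\rangle$. Conjugation by $P$ preserves the coset $gP$, so this element conjugates $g'$ to $g$. The sum of $\delta$ over $gP$ is therefore a positive multiple of $\delta(g)$, and $\delta(g)=0$.

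Finally, $a-\sw$ is the character of $\Lambda[G]/\Lambda$, where $\Lambda$ is embedded as the invariants.
\end{proof}

\begin{rem}\label{general}
The Artin character is defined for every finite Galois extension of complete discretely valued fields with separable residue extension. It is induced from the Artin character of the inertia group \cite[VI \S2]{Serre}, so it suffices to treat totally ramified extensions and to induce the resulting representation. If the residue field has characteristic zero then $\sw=0$. If it is imperfect, one first base changes to a complete extension of $K$ with the same uniformiser and perfect residue field. An Eisenstein polynomial stays Eisenstein under this base change, so $G$ and $i$ are unchanged. Theorem \ref{A} thus constructs the Artin representation in all of these cases.
\end{rem}

\subsection{Uniqueness and the Galois module $W(\OO_L)$}\label{secunique}

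We now show that the normal basis map gives the smallest coresolution. The argument is the usual one for the uniqueness of injective hulls.

\begin{prop}\label{unique}
For every coresolution $0\to M\to E'\to S'\to 0$ there is an isomorphism $S'\cong S\oplus D$, where $D$ is a finitely generated projective $\Lambda[G]$-module. If $S'^P=0$ then $S'\cong S$.
\end{prop}

\begin{proof}
Let $\iota'\colon M\to E'$ be the inclusion. Both $\iota$ and $\iota'$ split over $\Lambda$, since their cokernels are free. In particular $E'$ is complete and $\iota'$ is injective modulo $p$. By Lemma \ref{relproj} there is a $\Lambda[G]$-linear map $\alpha\colon E\to E'$ with $\alpha\iota=\iota'$. By Proposition \ref{lattice} the group $(E/p)^P$ is the image of $(M/p)^P$, so the reduction of $\alpha$ is injective on it. Lemma \ref{pgroup} shows that $\alpha$ is split injective over $\Lambda$, and then Lemma \ref{relproj} shows that it splits over $\Lambda[G]$.

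Hence $E'=\alpha(E)\oplus D$ and $S'\cong S\oplus D$. The module $D$ is a relatively projective lattice, so it is projective. If $S'^P=0$ then $(D/p)^P=D^P/p=0$. As $P$ is a $p$-group this forces $D/p=0$, and so $D=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The characterisation of $S$ follows from Propositions \ref{lattice} and \ref{unique}. If $H$ is normal, $S^H$ is the cokernel of a coresolution for $L^H/K$. The wild inertia group of this extension is $PH/H$, and $S^{PH}=0$, so $S^H\cong S_{L^H/K}$. The last isomorphism is the connecting homomorphism of $0\to M\to E\to S\to 0$.
\end{proof}

In particular the isomorphism class of $S$ depends neither on $\rho$ nor on $C$. Proposition \ref{unique} also shows that the restriction of $S_{L/K}$ to a subgroup $H$ is the sum of $S_{L/L^H}$ and a projective module. Conversely, the Swan lattice determines the Witt vectors in the following sense.

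\begin{cor}\label{structure}
Let $0\to\Omega\to D\to S\to 0$ be exact, with $D$ a finitely generated projective $\Lambda[G]$-module. Then there is an isomorphism of $\Lambda[G]$-modules
\[
W(\OO_L)\oplus D\cong\Omega\oplus E.
\]
\end{cor}

\begin{proof}
The pullback $E\times_SD$ is an extension of $D$ by $M$, which splits. It is also an extension of $E$ by $\Omega$. This one splits over $\Lambda$ because $D\to S$ does, and hence over $\Lambda[G]$ by Lemma \ref{relproj}.
\end{proof}

\begin{rem}\label{nofunctor}
No construction of the Swan representation over $\Lambda[1/p]$ can be functorial for the isomorphisms of extensions which are the identity on $k$, with the Galois action given by this functoriality. To see this, let $K_n=\Q_p(\zeta_{p^n})$. The extension $K_4/K_3$ has degree $p$ and ramification break $p^3-1$, so its Swan representation has dimension $(p^3-1)(p-1)$ and no invariants. By functoriality the action would extend to $\Gal(K_4/K_2)$, which is cyclic of order $p^2$. A generator would be annihilated by $\Phi_{p^2}$, and the dimension would be divisible by $p(p-1)$, which it is not.
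\end{rem}

\subsection{The comparison with Katz's construction}\label{secKatz}

Suppose that $K$ has characteristic $p$, that $k$ is algebraically closed, and that $G$ is a $p$-group. By a theorem of Harbater, Katz and Gabber \cite{Harbater}, \cite[\S1.4]{Katz}, there is a connected smooth projective $G$-cover $Y\to\mathbb{P}^1_k$ which is \'etale outside one totally ramified point $y$, and whose completion at $y$ is $L/K$. Katz's construction is based on the $\ell$-adic cohomology of this cover, and the Swan character is the sum of the characters of $H^1(Y;\Q_\ell)$ and $\Q_\ell[G]/\Q_\ell$. The Swan lattice is the integral $p$-adic counterpart.

\begin{prop}
There is an isomorphism of $\Lambda[G]$-lattices
\[
S_{L/K}\cong H^1(Y;W\OO_Y)\oplus\Lambda[G]/\Lambda.
\]
\end{prop}

\begin{proof}
Let $A$ be the ring of functions on $Y\setminus\{y\}$. For every $n$ there is an exact sequence
\[
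0\longrightarrow W_n(\m_L)\longrightarrow W_n(L)/W_n(A)\longrightarrow H^1(Y;W_n\OO_Y)\longrightarrow 0.
\]
For $n=1$ this is the usual description of $H^1(Y;\OO_Y)$ by principal parts, and the general case follows using the $V$-filtration. The transition maps are surjective, so in the limit we obtain an exact sequence
\begin{equation}\label{cech}
0\longrightarrow W(\m_L)\longrightarrow W(L)/W(A)\longrightarrow H^1(Y;W\OO_Y)\longrightarrow 0.
\end{equation}
Its last term is a lattice, by a theorem of Serre \cite{SerreTop}.

Since $A$ is a Galois extension of $A^G$, there is $b\in A$ with $\tr(b)=1$. The vector $\tr[b]$ has initial coordinate $1$, so it is a unit of $W(A^G)$, and therefore $W(A)$ contains an element whose transfer is $1$. Multiplication by this element shows, by Higman's criterion, that $W(A)$ and $W(L)/W(A)$ are relatively projective.

In particular $H^1(G;W(A))=0$. Since $M=\Lambda\oplus W(\m_L)$, we also have $H^1(G;W(\m_L))=0$ by Theorem \ref{H1}. Taking invariants in \eqref{cech} thus gives
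\[
H^1(Y;W\OO_Y)^G\cong W(K)/(W(A^G)+W(\m_K))\cong H^1(\mathbb{P}^1;W\OO)=0.
\]
The sum of \eqref{cech} and $0\to\Lambda\to\Lambda[G]\to\Lambda[G]/\Lambda\to0$ is then a coresolution whose cokernel has no invariants, and Proposition \ref{unique} applies.
\end{proof}

\subsection{Swan conductors and zeros of power series}\label{seczeros}

Suppose that $K$ is a finite extension of $\Q_p$ with $k=\F_{p^f}$, and let $\rho=\rho_\pi$ be the retraction of Proposition \ref{retraction}. The operator $X=V^f$ is $\Lambda$-linear, and $\iota$ is an equivariant map of finite free modules over the commutative ring $\Lambda\pow{X}$.

Let $\OO$ be the ring of integers of a finite extension of $\Lambda[1/p]$, and let $U$ be an $\OO[G]$-module which is finite free over $\OO$. Its Swan conductor is the inner product $\langle\sw,\chi_U\rangle$, where $\chi_U$ is its character over $\OO$. We write $M_U=\Hom_{\OO[G]}(U,\OO\otimes_\Lambda M)$, and similarly for $E$ and $S$. The following precise form of Corollary \ref{D} identifies the Swan conductor with a $\lambda$-invariant in the sense of Iwasawa theory.

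\begin{cor}
The $\OO\pow{X}$-modules $M_U$ and $E_U$ are free of the same finite rank. The determinant of $\iota\colon M_U\to E_U$, in any bases, is a unit times a distinguished polynomial whose degree is the Swan conductor of $U$.
\end{cor}

\begin{proof}
Both modules are kernels of maps between finite free $\OO\pow{X}$-modules. They are free since $\OO\pow{X}$ is a regular local ring of dimension two. The map $M_U\to E_U$ is injective, and its cokernel $D$ embeds in $S_U$. By lifting an element of $S_U$ to an $\OO$-linear map and summing its conjugates, we see that $D$ contains $|G|\cdot S_U$. By Theorem \ref{A}, $D$ is therefore free over $\OO$ of rank $n=\langle\sw,\chi_U\rangle$. In particular $D$ is a torsion $\OO\pow{X}$-module, so $M_U$ and $E_U$ have the same rank.

Let $\kappa$ be the residue field of $\OO$. The reduction of $\iota$ is a square matrix over $\kappa\pow{X}$ whose cokernel $\kappa\otimes_\OO D$ has dimension $n$. Its determinant thus has $X$-adic valuation $n$, and the claim follows from the Weierstrass preparation theorem.
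\end{proof}

\appendix

\section{Modules over $\Lambda[G]$}\label{app}

The results of this appendix are standard. We record them because our modules are mostly not finitely generated.

\subsection{Complete modules}

\begin{lemma}\label{complete}
Let $f\colon X\to X'$ be a map of complete $\Lambda$-modules. If $f$ is injective modulo $p$, then it is split injective with complete cokernel. If $f$ is surjective modulo $p$, then it is surjective.
\end{lemma}

\begin{proof}
Let $(x_i)$ lift a $k$-basis of $X/p$. Since $X$ is $p$-torsion free, the $x_i$ form a basis of $X/p^n$ over $\Lambda/p^n$ for every $n$, and so $X$ is the $p$-adic completion of the free module on the $x_i$. If $f$ is injective modulo $p$, the family $(f(x_i))$ extends to a lift of a basis of $X'/p$, which gives the first claim. The second follows by successive approximation.
\end{proof}

\begin{lemma}\label{pgroup}
Let $P$ be a finite $p$-group, and let $X$ and $X'$ be $\Lambda[P]$-modules which are complete over $\Lambda$.
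\begin{enumerate}[label=(\roman*)]
\item If the reduction of an equivariant map $f\colon X\to X'$ is injective on $(X/p)^P$, then $f$ is split injective over $\Lambda$ with complete cokernel.
\item Any finite subset of $X$ which generates $X_P$ over $\Lambda$ generates $X$ over $\Lambda[P]$. In particular $X$ is a lattice if $X_P$ is finitely generated.
\end{enumerate}
\end{lemma}

\begin{proof}
The augmentation ideal of $k[P]$ is nilpotent, so a non-zero $k[P]$-module has non-zero invariants and non-zero coinvariants. For (i) we apply this to the kernel of $f$ modulo $p$. For (ii) we apply it to the cokernel, modulo $p$, of the map $\Lambda[P]^n\to X$ defined by the subset. In both cases we conclude by Lemma \ref{complete}.
\end{proof}

\subsection{Relatively projective modules and Herbrand quotients}

A $\Lambda[G]$-module $X$ is \emph{relatively projective} if it is a summand of $\Lambda[G]\otimes_\Lambda X_0$ for some $\Lambda$-module $X_0$. By Higman's criterion \cite[\S3.6]{Benson} this is the case if and only if there is a $\Lambda$-linear endomorphism $\epsilon$ of $X$ with $\sum_{g\in G}g\epsilon g^{-1}=\id$.

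\begin{lemma}\label{relproj}
Let $X$ be relatively projective, and let $H$ be a subgroup of $G$.
\begin{enumerate}[label=(\roman*)]
\item The module $X$ is relatively projective over $H$, and $X^H$ is relatively projective over $G/H$ if $H$ is normal. Moreover $\hat{H}^\ast(H;X)=0$ and $(X/p)^H=X^H/p$.
\item Equivariant maps into $X$ extend along equivariant injections which split over $\Lambda$. Equivariant maps out of $X$ lift along equivariant surjections which split over $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The statements of (i) hold for $\Lambda[G]\otimes_\Lambda X_0$ and pass to summands. For (ii), let $\beta$ be a $\Lambda$-linear extension, respectively lift. Then $\sum_gg\epsilon\beta g^{-1}$, respectively $\sum_gg\beta\epsilon g^{-1}$, is an equivariant one.
\end{proof}

\begin{lemma}\label{herbrand}
Let $Z=\langle z\rangle$ have order $p$, and let $X$ be a $\Lambda[Z]$-lattice. Then
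\[
\chi_X(z)=\len_\Lambda\hat{H}^0(Z;X)-\len_\Lambda\hat{H}^{-1}(Z;X).
\]
\end{lemma}

\begin{proof}
The right-hand side is the Herbrand quotient written additively. It is additive in short exact sequences and vanishes on modules of finite length (cf. \cite[VIII \S4]{Serre}), so it depends only on $X[1/p]$. Since $\Phi_p$ is irreducible over $\Lambda[1/p]$, it suffices to consider $X=\Lambda$ and $X=\Lambda[\zeta_p]$. In the first case the two cohomology groups are $k$ and $0$, and the trace is $1$. In the second they are $0$ and $k$, and the trace is $-1$.
\end{proof}

\phantomsection\addcontentsline{toc}{section}{References}
\begin{thebibliography}{DKNP23}

\bibitem[Abe24]{Abe} T.~Abe, \emph{On the Serre conjecture for Artin characters in the geometric case}, arXiv:2405.19601.

\bibitem[Art31]{Artin} E.~Artin, \emph{Die gruppentheoretische Struktur der Diskriminanten algebraischer Zahlk\"orper}, J. Reine Angew. Math. \textbf{164} (1931), 1--11.

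\bibitem[Ben91]{Benson} D.~J. Benson, \emph{Representations and cohomology I}, Cambridge University Press, 1991.

\bibitem[DKNP22]{DKNP1} E.~Dotto, A.~Krause, T.~Nikolaus and I.~Patchkoria, \emph{Witt vectors with coefficients and characteristic polynomials over non-commutative rings}, Compos. Math. \textbf{158} (2022), 366--408.

\bibitem[DKNP23]{DKNP2} E.~Dotto, A.~Krause, T.~Nikolaus and I.~Patchkoria, \emph{Witt vectors with coefficients and TR}, arXiv preprint, December 2023.

\bibitem[Fon71]{Fontaine} J.-M. Fontaine, \emph{Groupes de ramification et repr\'esentations d'Artin}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{4} (1971), 337--392.

\bibitem[Har80]{Harbater} D.~Harbater, \emph{Moduli of $p$-covers of curves}, Comm. Algebra \textbf{8} (1980), 1095--1122.

\bibitem[Hes04]{HessGal} L.~Hesselholt, \emph{Galois cohomology of Witt vectors of algebraic integers}, Math. Proc. Cambridge Philos. Soc. \textbf{137} (2004), 551--557.

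\bibitem[Hes15]{HessBig} L.~Hesselholt, \emph{The big de Rham--Witt complex}, Acta Math. \textbf{214} (2015), 135--207.

\bibitem[HP10]{HP1} A.~Hogadi and S.~Pisolkar, \emph{On cohomology of Witt vectors of algebraic integers and a conjecture of Hesselholt}, arXiv:1011.3350.

\bibitem[HP12]{HP2} A.~Hogadi and S.~Pisolkar, \emph{Remark on equicharacteristic analogue of Hesselholt's conjecture on cohomology of Witt vectors}, arXiv:1210.3997.

\bibitem[Kat86]{Katz} N.~M. Katz, \emph{Local-to-global extensions of representations of fundamental groups}, Ann. Inst. Fourier \textbf{36} (1986), no.~4, 69--106.

\bibitem[Lau87]{Laumon} G.~Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES \textbf{65} (1987), 131--210.

\bibitem[Ong11]{Ong} W.~Ong, \emph{An alternative proof of Hesselholt's conjecture on Galois cohomology of Witt vectors of algebraic integers}, arXiv:1108.1744.

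\bibitem[Ser58]{SerreTop} J.-P. Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico City, 1958, 24--53.

\bibitem[Ser60]{SerreRat} J.-P. Serre, \emph{Sur la rationalit\'e des repr\'esentations d'Artin}, Ann. of Math. (2) \textbf{72} (1960), 405--420.

\bibitem[Ser79]{Serre} J.-P. Serre, \emph{Local fields}, Graduate Texts in Mathematics 67, Springer, 1979.

\bibitem[Wei46]{Weil} A.~Weil, \emph{L'avenir des math\'ematiques}, Bol. Soc. Mat. S\~ao Paulo \textbf{1} (1946), 55--68.

\end{thebibliography}

\end{document}
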